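\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\Ad{\mathbb A}
\def\A{{\mathcal A}}\def\C{{\mathcal C}}\def\D{{\mathcal D}}
\def\K{{\mathcal K}}\def\LL{{\mathcal L}}\def\OO{{\mathcal O}}
\def\W{{\mathcal W}}
\def\ga{{\mathfrak a}}\def\gb{{\mathfrak b}}\def\gc{{\mathfrak c}}
\def\gd{{\mathfrak d}}\def\gn{{\mathfrak n}}\def\gp{{\mathfrak p}}
\def\SL{{\rm SL}}\def\GL{{\rm GL}}
\def\d{\,{\rm d}}\def\epsilon{\varepsilon}
\def\fine{{\hfill\qedsymbol}}
\renewcommand{\S}{{\mathcal S}}

\begin{document}

\title[]{The Selberg class of degree 2 over a totally real field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Let $K\neq\QQ$ be a totally real field. We consider Dirichlet series over $K$ whose unramified twists satisfy functional equations of degree 2 of Selberg's general type, with no arithmetic assumption on the conductor. We show that the gamma factors are those of Hecke or of Maass, that the conductor is an integral ideal, and that the entire series come from Hilbert--Maass forms on congruence subgroups. If Selberg's Euler product and Ramanujan axioms also hold, the series is an automorphic $L$-function of $\GL_2$ over $K$.

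\section{Introduction}

This paper is about the converse problem for $L$-functions of degree 2 satisfying the axioms of Selberg \cite{Sel}; see Perelli \cite{Per} for a survey. The axioms allow gamma factors $\prod_j\Gamma(\lambda_js+\mu_j)$ with arbitrary $\lambda_j>0$, an arbitrary real conductor, and Euler factors of unspecified shape. Three standard conjectures say that this freedom is only apparent: one can take all $\lambda_j=1/2$, the conductor is integral, and every member of the class is automorphic. Over $\QQ$ they were proved for degrees less than 2 by Conrey--Ghosh \cite{CG} and Kaczorowski--Perelli \cite{KP1}, \cite{KP7}, and for degree 2 and conductor 1 in \cite{KPc}. For larger conductors see Booker--Farmer--Lee \cite{BFL}, who assume functional equations for additive twists, and Booker--Lee--Zubrilina \cite{BLZ}, who prescribe the shape of the local factors.

Over a number field $K$, the shifts $F(s+it)$ are replaced by the twists by the Hecke characters unramified at all finite places. Converse theorems in degree 2 using only these twists are due to Doi--Naganuma \cite{DN}, Zhang \cite{Zh} and Li--Zhang \cite{LZ}. All of them assume that the gamma factors are those of $\GL_2$ and that the conductor is an integral ideal. Here we start from Selberg's axioms, transcribed to $K$ as below, and prove the three conjectures in degree 2 over every totally real field $K\neq\QQ$. The proof needs a unit of infinite order, so it does not settle the original case $K=\QQ$.

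\medskip
Let $K\subset\RR^n$ be totally real of degree $n\geq2$, with ring of integers $\OO$ and different $\gd$. Let $\C$ be the group of pairs $(\ga,x)$, where $\ga$ is a fractional ideal and $x\in(\RR^\times)^n$, modulo the pairs $(\xi\OO,\xi)$ with $\xi\in K^\times$. Put $|(\ga,x)|=N\ga^{-1}\prod_v|x_v|$, and let $\C^1$ be the compact subgroup of elements of norm 1. The unitary characters of $\C$ are the Hecke characters mentioned above. We write them as
\[
\chi(\ga,x)=\chi(\ga)\prod_{v=1}^n({\rm sgn}\,x_v)^{\delta_v}|x_v|^{it_v},\qquad \delta_v\in\{0,1\},\quad t_v\in\RR .
\]
With $\bar f(s)=\overline{f(\bar s)}$, a {\sl local factor of degree $2$} is a pair of functions
\[
G_\delta(s)=\omega\,\frac{\gamma(s)}{\bar\gamma(1-s)},\qquad \gamma(s)=Q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)\qquad(\delta=0,1),
\]
where $|\omega|=1$, $\lambda_j>0$, $\Re\mu_j\geq0$, $\sum_j\lambda_j=1$ and $2\pi Q\prod_j\lambda_j^{\lambda_j}=1$. All the data may depend on the parity $\delta$, but we require the two functions to have the same Stirling expansion:
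\begin{equation}\label{stab}
G_1(s)/G_0(s)=1+O(|t|^{-A})\quad\text{for every $A$, as $|t|\to\infty$ in vertical strips.}
\end{equation}
The class $\S_2^\sharp(K)$ consists of the non-zero families
\[
F(s,\chi)=\sum_{\ga\subset\OO}a(\ga)\chi(\ga)N\ga^{-s}
\]
with the following properties:

\smallskip\noindent
{\sl i)} the series converge absolutely for $\sigma=\Re s>1$;

\noindent
{\sl ii)} each $F(s,\chi)$ becomes entire of finite order after multiplication by a non-zero polynomial, and $F(s,\chi)$ is entire unless $\chi|_{\C^1}$ lies in a certain finite set;

\noindent
{\sl iii)} there are $c\in\C$ and local factors $(G_{v,0},G_{v,1})$ of degree 2 such that, for all $\chi$,
\begin{equation}\label{FE}
\overline{F(1-\bar s,\chi)}=\overline{\chi(c)}\,|c|^{1/2-s}\prod_{v=1}^nG_{v,\delta_v}(s+it_v)\,F(s,\chi).
\end{equation}

\noindent
We call $F$ {\sl entire} if every $F(s,\chi)$ is entire. The subclass $\S_2(K)$ is defined by two more axioms:

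\smallskip\noindent
{\sl iv)} $a(\ga)\ll N\ga^\epsilon$ for every $\epsilon>0$;

\noindent
{\sl v)} as a formal series over ideals, $\log\sum a(\ga)N\ga^{-s}=\sum b(\ga)N\ga^{-s}$, where $b$ is supported on prime powers and $b(\ga)\ll N\ga^{\vartheta}$ for some $\vartheta<1/2$.

\smallskip\noindent
The normalization of $Q$ is no restriction, since $n$ arbitrary real scaling parameters are contained in $c$. Condition \eqref{stab} is empty if the local factor does not depend on $\delta$, and it holds for the local factors of $\GL_2(\RR)$. In particular, $\S_2(K)$ contains $L(s,\pi\otimes\chi)$ for every isobaric automorphic representation $\pi$ of $\GL_2(\Ad_K)$ which is tempered at all places.

Our first result determines the gamma factors. Let $\Gamma_\RR(s)=\pi^{-s/2}\Gamma(s/2)$ and $X_\delta(s)=i^\delta\Gamma_\RR(s+\delta)/\Gamma_\RR(1-s+\delta)$ for $\delta=0,1$, the index being read modulo 2.

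\bigskip
{\bf Theorem 1.} {\sl Let $F\in\S_2^\sharp(K)$. Then each local factor in \eqref{FE} has one of the following forms, with $|\omega|=1$ independent of $\delta$:
\[
\begin{split}
&\text{Hecke type:}\quad G_\delta(s)=\omega(2\pi)^{1-2s}\frac{\Gamma(s+\nu)}{\Gamma(1-s+\bar\nu)},\qquad\Re\nu\geq0;\\
&\text{Maass type:}\quad G_\delta(s)=\omega X_{\delta+j}(s+\nu)X_{\delta+j'}(s+\nu'),\qquad \nu,\nu'\in i\RR,\ \ j,j'\in\{0,1\}.
\end{split}
\]}

We attach to each local factor a weight $k$, a real number $\theta$ and a function $W$ on $\RR^\times$. For the Hecke type, $k=1+2\Re\nu$, $\theta=2\Im\nu$, $W(\xi)=\xi^\nu e^{-2\pi\xi}$ for $\xi>0$, and $W(\xi)=0$ for $\xi<0$. Otherwise $k=|j-j'|$, $i\theta=\nu+\nu'$ and $W(\xi)=|\xi|^{-1/2}\W({\rm diag}(\xi,1))$. Here $\W$ is the Whittaker function of weight $k$, with respect to $e(x)=e^{2\pi ix}$, of the principal series induced from ${\rm sgn}^j|\cdot|^\nu$ and ${\rm sgn}^{j'}|\cdot|^{\nu'}$. For $z=x+iy$ in the product of $n$ upper half-planes let
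\[
f_\ga(z)=\sum_{0\neq\xi\in\ga^{-1}}a(\xi\ga)\prod_{v=1}^ny_v^{(1-i\theta_v)/2}W_v(\xi_vy_v)e(\xi_vx_v).
\]

\medskip
{\bf Theorem 2.} {\sl Let $F\in\S_2^\sharp(K)$. Then $c$ is the class of $(\gn\gd^2,1)$ for an integral ideal $\gn$, and the weights $k_v$ lie either all in $\ZZ$ or all in $\frac12+\ZZ$. If $F$ is entire, every $f_\ga$ is a Hilbert--Maass form of weight $(k_v)$ on a congruence subgroup of $\SL_2(\OO)$, with trivial multiplier in the first case and with the theta multiplier in the second.}

\bigskip
{\bf Remarks. 1.} Theorem 2 has no analogue over $\QQ$, where the groups $G(\lambda)$ of Hecke \cite{He} give solutions for every real conductor $\lambda^2>4$.

{\bf 2.} If $F$ has poles, the last assertion applies to the product of $F$ by a suitable Dirichlet polynomial; see Lemma 2.1.

\bigskip
With the Euler product we obtain a complete description, poles included.

\bigskip
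{\bf Theorem 3.} {\sl Let $F\in\S_2(K)$. Then there is an automorphic representation $\pi$ of $\GL_2(\Ad_K)$, either unitary cuspidal or the isobaric sum of two unitary Hecke characters, such that $F(s,\chi)=L(s,\pi\otimes\chi)$ for all $\chi$.}

\bigskip
{\bf Corollary.} {\sl Let $F\in\S_2(K)$. If $F(s,1)$ has a pole at $s=1$, then $F(s,1)=\zeta_K(s)L(s,\psi)$ for a Hecke character $\psi$. If the pole is multiple, then $F(s,1)=\zeta_K(s)^2$.}

\bigskip
The closest earlier result is that of Li--Zhang \cite{LZ}. It holds over every field with infinitely many units and needs no Ramanujan bound. However, it starts from an irreducible admissible representation of $\GL_2(\Ad_K)$ with automorphic central character and entire twists. In Theorem 3 the shape of the gamma factors and of the Euler factors, the conductor and the central character all belong to the conclusion.

The main step is Theorem 1. We use a local version of the transformation formula for linear twists of Kaczorowski--Perelli \cite[Theorem 2]{KPt}, in which the first correction term carries a polynomial of degree 2. We apply it along the powers of a unit and pass to the limit. The main terms give an exact summation formula, and the correction terms give a difference equation for the gamma factor. Theorems 2 and 3 then follow with the help of known results on Hilbert modular groups, quoted where they are used.

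\section{Proof of Theorem 1}

{\bf 1. Definitions and notation.} We write $s=\sigma+it$, $e_T(x)=e(Tx)$, $D=x\,\frac{\rm d}{{\rm d}x}$, $\langle x,y\rangle=\sum_vx_vy_v$, and $U$ for the group of totally positive units. Let $\D=C_c^\infty(\RR^\times)$. Let $\K$ be the space of smooth functions $g$ on $\RR^\times$ with $D^jg(x)\ll|x|^{-\sigma}$ for every $j\geq0$ and every $\sigma>0$. For $g\in\K$ the Mellin transforms
\[
\tilde g_\delta(s)=\int_{\RR^\times}g(x)({\rm sgn}\,x)^\delta|x|^{s-1}\d x
\]
are holomorphic for $\sigma>0$ and decay rapidly in vertical strips.

Let $(G_0,G_1)$ be a local factor of degree 2. Each $G_\delta$ is holomorphic for $\sigma>0$ and satisfies $G_\delta(s)\bar G_\delta(1-s)=1$. By Stirling's formula and \eqref{stab}, as $t\to\pm\infty$,
\begin{equation}\label{stir}
G_\delta(s)\sim\omega_\pm\Big(\frac{|t|}{2\pi}\Big)^{2s-1+i\theta_0}e^{-2it}\sum_{j\geq0}b_j(\sigma)t^{-j}.
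\end{equation}
Here $|\omega_\pm|=1$, $\theta_0\in\RR$ and $b_0=1$. None of these data depends on $\delta$, and the $b_j(\sigma)$ do not depend on the sign of $t$.

For $g,\phi\in\K$ we write $\phi=Hg$ if $\tilde\phi_\delta(s)=G_\delta(s)\tilde g_\delta(1-s)$ on $\sigma=1/2$ for $\delta=0,1$. If $g\in\D$, then $Hg\in\K$ exists, and for every $\sigma>0$
\begin{equation}\label{H}
Hg(x)=\frac12\sum_{\delta=0}^1\frac{({\rm sgn}\,x)^\delta}{2\pi i}\int_{(\sigma)}G_\delta(s)\tilde g_\delta(1-s)|x|^{-s}\d s.
\end{equation}
For each $x\neq0$ the functional $g\mapsto Hg(x)$ on $\D$ is non-zero, and
\begin{equation}\label{dil}
H\big(g(\cdot/E)\big)(x)=|E|\,Hg(Ex)\qquad(E\in\RR^\times).
\end{equation}
The transform at the place $v$ is denoted by $H_v$.

Finally, for $1<\sigma<\sigma'$ we have
\begin{equation}\label{conv}
\sum_{0\neq\xi\in\ga^{-1}}|a(\xi\ga)|\prod_v\min(|\xi_v|^{-\sigma},|\xi_v|^{-\sigma'})<\infty.
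\end{equation}
This follows from {\sl i)}, since $\sum_{\epsilon\in U}\prod_v\min(1,|\epsilon_v\xi_v|^{\sigma-\sigma'})$ is bounded when $|N\xi|$ is bounded below. Hence the sums below converge absolutely, even with polynomial weights in $\xi$.

\bigskip
{\bf 2. Lemmas.} Throughout, $F\in\S_2^\sharp(K)$.

\medskip
{\bf Lemma 2.1.} {\sl For every prime $\gp$ there is a polynomial $R$ with $R(0)=1$ such that $R(\chi(\gp)N\gp^{1/2-s})F(s,\chi)$ is an entire member of $\S_2^\sharp(K)$. It has the same local factors as $F$ up to a constant of modulus $1$, and $c$ is replaced by $c\cdot(\gp^{\deg R},1)$.}

\medskip
{\sl Proof.} Let $X=\chi(\gp)N\gp^{1/2-s}$. By {\sl ii)}, the poles of the functions $F(s,\chi)$ have orders at most some $M$, and $X$ takes only finitely many values $x_i$ at them. Take $R(X)=\prod_i(1-X/x_i)^M(1-\bar x_iX)^M$. Then $\bar R(1/X)=\omega X^{-\deg R}R(X)$ with $|\omega|=1$, which gives the functional equation. \fine

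\medskip
Fix a representative $(\gc,q)$ of $c$ and a fractional ideal $\ga$, and put $a(\gb)=0$ for non-integral $\gb$. Define
\[
m(\phi)=\sum_{\xi\in K^\times}a(\xi\ga)\phi(\xi),\qquad m'(g)=N\ga\,|c|^{1/2}\sum_{\eta\in K^\times}\overline{a(\eta\gc\ga^{-1})}\,g(q\eta).
\]
These measures are invariant under $U$. They are supported on the lattices $\LL=\ga^{-1}$ and $\LL'=q\ga\gc^{-1}$, whose duals are $\LL^\vee=\ga\gd^{-1}$ and $\LL'^\vee=q^{-1}\gc\ga^{-1}\gd^{-1}$.

\medskip
{\bf Lemma 2.2.} {\sl If $F$ is entire, $g_v,\phi_v\in\K$ and $\phi_v=H_vg_v$, then $m(\otimes\phi_v)=m'(\otimes g_v)$.}

\medskip
{\sl Proof.} For $y=(\gb,x)\in\C$ let $\Theta(y)=|y|^{1/2}\sum_\xi a(\xi\gb)\prod_v\phi_v(\xi_vx_v)$. Define $\Theta'$ in the same way from $\bar a$ and the $g_v$. Both are continuous. Unfolding gives, for $\sigma>1$ and $\sigma<0$ respectively,
\[
\begin{split}
\int_\C\Theta(y)\chi(y)|y|^{s-1/2}\d y&=F(s,\chi)\prod_v\tilde\phi_{v,\delta_v}(s+it_v),\\
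\int_\C\Theta'(c/y)\chi(y)|y|^{s-1/2}\d y&=\chi(c)|c|^{s-1/2}\,\overline{F(1-\bar s,\chi)}\prod_v\tilde g_{v,\delta_v}(1-s-it_v).
\end{split}
\]
For fixed $\chi$, the function $F(s,\chi)$ has polynomial growth in vertical strips, by Phragm\'en--Lindel\"of. So both inverse Mellin integrals may be moved to $\sigma=1/2$, where they agree by \eqref{FE}. Hence $\Theta(y)$ and $\Theta'(c/y)$ have the same Fourier coefficients on every coset of $\C^1$, and are equal. Now take $y=(\ga,1)$. \fine

\medskip
The next lemma is the local version of \cite[Theorem 2]{KPt}. We prove it directly, since we need uniformity in the twist.

\medskip
{\bf Lemma 2.3.} {\sl Given a local factor of degree $2$, there are constants $\kappa_\pm$ of modulus $1$ and polynomials $P_j$, with $P_0=1$ and $\deg P_1=2$, such that the following holds. Put $\kappa(y)=\kappa_{{\rm sgn}\,y}|y|^{i\theta_0}$. For fixed $g\in\D$, $J\geq1$ and $\sigma>0$,
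\[
|T|\,H(e_Tg)(T^2x)=\kappa(Tx)e(-Tx)\sum_{j<J}\frac{(P_j(D)g)(x)}{(Tx)^j}+O\big(|T|^{-J}|x|^{-\sigma}\big)
\]
uniformly for real $|T|\geq1$ and $x\neq0$.}

\medskip
{\sl Proof.} By \eqref{dil} with $E=-1$ we may assume that $g$ is supported in a compact interval $I\subset(0,\infty)$. Then \eqref{H} reads
\[
H(e_Tg)(T^2x)=\frac1{2\pi}\int_\RR\frac{G_0(s)+({\rm sgn}\,x)G_1(s)}2\int_0^\infty(T^2|x|y)^{-s}e(Ty)g(y)\d y\d t.
\]
Let $w\in C_c^\infty(0,\infty)$ equal 1 near $I$. Where $w(t/2\pi T)\neq1$, the phase of the inner integral has derivative $\gg|T|+|t|$ in absolute value. So inserting the factor $w(t/2\pi T)$ causes an error $O(|T|^{-A}|x|^{-\sigma})$ for every $A$. If $x<0$, the remaining integral is equally small by \eqref{stab}.

Let $x>0$. Put $t=2\pi Tu$ and insert \eqref{stir}. Up to $O(|T|^{-J-1}x^{-\sigma})$ we get
\[
\omega_\pm|T|^{i\theta_0}\iint e\Big(T\Big(y+u\log\frac{u^2}{xy}-2u\Big)\Big)\frac{u^{2\sigma-1+i\theta_0}}{(xy)^\sigma}g(y)w(u)\sum_{j\leq J}\frac{b_j(\sigma)}{(2\pi Tu)^j}\d y\d u.
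\]
For $x$ outside a suitable compact subset of $(0,\infty)$ we have $|\log(u^2/xy)|\geq1$ on the support, and integration by parts in $u$ gives $O(|T|^{-A}x^{-\sigma})$. For $x$ in that compact set we replace $(y,u)$ by $(xy,xu)$ and obtain
\[
\omega_\pm x|Tx|^{i\theta_0}\iint e(Tx\Psi(y,u))\,u^{2\sigma-1+i\theta_0}y^{-\sigma}g(xy)w(xu)\sum_{j\leq J}\frac{b_j(\sigma)}{(2\pi Txu)^j}\d y\d u,
\]
where $\Psi=y+u\log(u^2/y)-2u$. The only critical point of $\Psi$ is $(1,1)$. There $\Psi=-1$ and the Hessian is $\left(\begin{smallmatrix}1&-1\\-1&2\end{smallmatrix}\right)$, with inverse $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Stationary phase \cite[Theorem 7.7.5]{Ho} gives the stated expansion in powers of $1/Tx$. Only the constant in front depends on the sign of $T$, and the $P_j$ do not depend on $\sigma$ because the left hand side does not. The second derivative of $g$ enters the term $j=1$ only through the upper left entry of the inverse Hessian, so $P_1$ has leading term $\frac i{2\pi}D^2$. \fine

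\medskip
{\bf Lemma 2.4.} {\sl For $\phi\in\D$ there are $\phi_0,\dots,\phi_7\in\D$, with $\phi_0(x)=x\phi(x)$, such that for $T\geq1$}
\[
x\,H(e_T\phi)(x)=\sum_{j=0}^7T^{2-j}H(e_T\phi_j)(x)+O\big(T^{-1}\min(|x|^{-2},|x|^{-3})\big).
\]

{\sl Proof.} Since $P_0=1$, we can define the $\phi_j$ recursively by
\[
\sum_{i+j=l}x^{-i}P_i(D)\phi_j=x^{1-l}P_l(D)\phi\qquad(0\leq l\leq7).
\]
By Lemma 2.3 with $J=8$ and with $x/T^2$ in place of $x$, the error is then $O(T^{-7}|x/T^2|^{-\sigma})$. Take $\sigma=2$ and $\sigma=3$. \fine

\medskip
{\bf Lemma 2.5.} {\sl Let $P$ be a polynomial and $C$ a constant. If $H(x^{-1}P(D)h)(1)=C\,Hh(1)$ for all $h\in\D$, then $P(s)G_{1-\delta}(s)=C\,G_\delta(s+1)$ for $\delta=0,1$.}

\medskip
{\sl Proof.} The Mellin transform of $x^{-1}P(D)h$ of parity $1-\delta$ takes the value $P(s)\tilde h_\delta(-s)$ at $1-s$. By \eqref{H}, the hypothesis therefore says that
\[
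\sum_\delta\int_{(1/2)}\big(P(s)G_{1-\delta}(s)-C\,G_\delta(s+1)\big)\tilde h_\delta(-s)\d s=0.
\]
Taking $h$ even or odd, we see that each bracket is a function of $t$ of polynomial growth whose Fourier transform is zero. \fine

\medskip
The following lemma is the main point of the proof.

\medskip
{\bf Lemma 2.6.} {\sl For each local factor in \eqref{FE} there are complex numbers $\nu,\nu'$ such that}
\begin{equation}\label{rec}
G_{1-\delta}(s+1)=-(2\pi)^{-2}(s+\nu)(s+\nu')G_\delta(s)\qquad(\delta=0,1).
\end{equation}

{\sl Proof.} By Lemma 2.1 we may assume that $F$ is entire. Choose $\ga$ with $a(\ga)\neq0$. The support $\Xi\subset\LL$ of $m$ is then non-empty and invariant under $U$; all sums over $\xi$ run over $\Xi$. We number the places so that the one under consideration is $v=2$. A star indicates that the first coordinate is omitted, so that $\xi_*=(\xi_2,\dots,\xi_n)$, $g_*=g_2\otimes\dots\otimes g_n$ and $H_*=H_2\otimes\dots\otimes H_n$. We write $B_j$ for the operator $x^{-1}P_1(D)$ of the $j$-th local factor, acting on the $j$-th variable.

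\smallskip
{\sl Step 1: an identity for each power of a unit.} By Dirichlet's theorem there is $\epsilon\in U$ with $\epsilon_1>1>\epsilon_2\geq\epsilon_j$ for all $j\geq2$. For $l\geq1$ let $E_1=\epsilon_1^l$, and $E_j=\epsilon_j^{-l}$ for $j\geq2$. Then $E_1=E_2\cdots E_n$, and $E_2=\min_jE_j$ tends to infinity with $l$. Fix a non-zero $\beta\in\LL'^\vee$; none of its coordinates vanishes. Put
\[
T_1=\beta_1E_1,\qquad T_j=-\beta_jE_j\quad(j\geq2),\qquad r_j=\xi_j/\beta_j^2\quad(j\geq1).
\]
For $g_j\in\D$, the two functions
\[
e(\beta_1\eta_1)\prod_{j=1}^ng_j(\eta_j/E_j)\qquad\text{and}\qquad\prod_{j=2}^ne(-\beta_j\eta_j)\prod_{j=1}^ng_j(\eta_j/E_j)
\]
agree on $\LL'$, so $m'$ takes the same value on them. Apply Lemma 2.2 and \eqref{dil} to both. Replace $\xi$ by $\epsilon^l\xi$ in the first sum and by $\epsilon^{-l}\xi$ in the second. This gives
\[
\sum_\xi a(\xi\ga)H_1(e_{T_1}g_1)(T_1^2r_1)\,H_*g_*(\xi_*)=\sum_\xi a(\xi\ga)H_1g_1(\xi_1)\prod_{j\geq2}H_j(e_{T_j}g_j)(T_j^2r_j).
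\]
Now multiply by $E_1=E_2\cdots E_n$, use Lemma 2.3 with $J=2$, and sum the errors by \eqref{conv}. We get
\begin{equation}\label{approx}
\begin{split}
&\sum_\xi A(\xi)e(\langle x_l,\xi\rangle)\,(g_1+T_1^{-1}B_1g_1)(r_1)\,H_*g_*(\xi_*)\\
&\quad=\sum_\xi A'(\xi)e(\langle y_l,\xi\rangle+z_l)\,H_1g_1(\xi_1)\Big(g_*+\sum_{j\geq2}T_j^{-1}B_jg_*\Big)(r_*)+O(E_2^{-2}).
\end{split}
\end{equation}
Here $x_l,y_l\in\RR^n$ come from the phases $e(-T_jr_j)$, and $z_l\in\RR$ comes from the imaginary powers of the $E_j$. The coefficients $A(\xi)$ and $A'(\xi)$ do not depend on $l$, and their absolute values are positive constant multiples of $|a(\xi\ga)|$. None of these quantities depends on the $g_j$.

\smallskip
{\sl Step 2: the limit and its first variation.} Regard $(x_l,y_l,z_l)$ as a point of the compact torus $(\RR^n/\LL^\vee)^2\times\RR/\ZZ$, and pass to a subsequence along which it converges. Absorbing the limit into $A$ and $A'$, we may assume that $(x_l,y_l,z_l)\to0$ in $\RR^{2n+1}$. Then \eqref{approx} gives
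\begin{equation}\label{zero}
\sum_\xi A(\xi)g_1(r_1)H_*g_*(\xi_*)=\sum_\xi A'(\xi)H_1g_1(\xi_1)g_*(r_*)
\end{equation}
for all $g_j\in\D$. Let $\rho_l=|(x_l,y_l,z_l)|+E_2^{-1}$. Along a further subsequence,
\[
(x_l,y_l,z_l)/\rho_l\to(u,u',u_0),\qquad 1/(T_j\rho_l)\to\tau_j.
\]
By construction,
\begin{equation}\label{nondeg}
(u,u',u_0,\tau_2)\neq0,\qquad\text{and $\tau_2=0$ implies $\tau_j=0$ for all $j$.}
\end{equation}
Subtract \eqref{zero} from \eqref{approx}, divide by $\rho_l$ and let $l\to\infty$. Since $E_2^{-2}\leq\rho_l^2$, the result is
\[
\begin{split}
&\sum_\xi A(\xi)\big(2\pi i\langle u,\xi\rangle g_1+\tau_1B_1g_1\big)(r_1)\,H_*g_*(\xi_*)\\
&\qquad=\sum_\xi A'(\xi)H_1g_1(\xi_1)\big(2\pi i(u_1'\xi_1+u_0)g_*+Mg_*\big)(r_*).
\end{split}
\]
Here $M=\sum_{j\geq2}M_j$, where $M_j=\tau_jB_j+2\pi iu_j'\beta_j^2x$ acts on the $j$-th variable $x$. We move the terms containing $u_0$ and $M$ to the left by means of \eqref{zero}. With
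\[
Y(\xi)=H_*g_*(\xi_*),\qquad Z(\xi)=2\pi i(\langle u,\xi\rangle-u_0)Y(\xi)-H_*(Mg_*)(\xi_*),
\]
we find
\begin{equation}\label{one}
\sum_\xi A(\xi)\big(g_1(r_1)Z(\xi)+\tau_1B_1g_1(r_1)Y(\xi)\big)=2\pi iu_1'\sum_\xi A'(\xi)\,\xi_1H_1g_1(\xi_1)\,g_*(r_*).
\end{equation}

\smallskip
{\sl Step 3: isolating one term.} In \eqref{one} take $g_1=e_T\phi$, with $\phi\in\D$ fixed and $T\to+\infty$. We have $B_1g_1=e_T\cdot(T^2\psi_0+T\psi_1+\psi_2)$, with $\psi_j\in\D$ independent of $T$. By Lemma 2.4, \eqref{conv} and \eqref{zero}, the right hand side of \eqref{one} equals
\[
2\pi iu_1'\sum_{j=0}^2T^{2-j}\sum_\xi A(\xi)e(Tr_1)\phi_j(r_1)Y(\xi)+O(T^{-1}).
\]
So \eqref{one} takes the form $T^2V_0(T)+TV_1(T)+V_2(T)=O(T^{-1})$, where each $V_j$ is an absolutely convergent series in the exponentials $e(Tr_1)$. The frequencies $r_1$ are distinct, because $\xi\mapsto\xi_1$ is injective on $K$. If such a series tends to 0, then all its coefficients vanish, as one sees by taking mean values. Applying this in turn to $V_0$, $V_1$ and $V_2$, we get for every $\xi\in\Xi$
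\[
(2\pi iu_1'\phi_0-\tau_1\psi_0)(r_1)Y(\xi)=0,\qquad\phi(r_1)Z(\xi)=(2\pi iu_1'\phi_2-\tau_1\psi_2)(r_1)Y(\xi).
\]
Given $\xi$, choose $\phi$ with $\phi(r_1)=1$. The second equation shows that
\begin{equation}\label{eig}
H_*(Mg_*)(\xi_*)=C(\xi)H_*g_*(\xi_*),
\end{equation}
with $C(\xi)$ independent of $g_*$. Since $\phi_0(r_1)=r_1\neq0$, and $Y(\xi)\neq0$ for some $g_*$, the two equations also show that
\begin{equation}\label{tau}
\tau_1=0\quad\text{implies}\quad u_1'=0\ \text{ and }\ Z=0\text{ on }\Xi.
\end{equation}

\smallskip
{\sl Step 4: the difference equation.} Let $j\geq2$. In \eqref{eig} fix the $g_i$ with $i\neq j$ so that $H_ig_i(\xi_i)\neq0$. We obtain $H_j(M_jg)(\xi_j)=C_j(\xi)H_jg(\xi_j)$ for all $g\in\D$, with some constant $C_j(\xi)$. For $g(x)=h(\xi_jx)$ this becomes, by \eqref{dil},
\begin{equation}\label{ode}
\tau_jH_j(B_jh)(1)+2\pi iu_j'\beta_j^2\xi_j^{-2}H_j(xh)(1)=\xi_j^{-1}C_j(\xi)H_jh(1).
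\end{equation}
Suppose $u_j'\neq0$. Subtracting \eqref{ode} at $\xi$ from \eqref{ode} at $\epsilon\xi$, we see that $H_j(xh)(1)$ is a constant multiple of $H_jh(1)$. By Lemma 2.5, applied with $xh$ in place of $h$, the quotient $G_{j,\delta}(s+1)/G_{j,1-\delta}(s)$ is constant. But by \eqref{stir} it is asymptotic to $(t/2\pi)^2$. Hence $u_j'=0$ for all $j\geq2$.

Suppose now that $\tau_2=0$. By \eqref{nondeg} and \eqref{tau} we have $u'=0$, $M=0$ and $Z=0$, so that $\langle u,\xi\rangle=u_0$ on $\Xi$. The set $\Xi$ is invariant under $U$, and the $n$ coordinates and the constant 1 are distinct characters of $U$. Therefore $u=0$ and $u_0=0$, which contradicts \eqref{nondeg}.

Thus $\tau_2\neq0$. By \eqref{ode} with $j=2$ and Lemma 2.5, $P_1(s)G_{2,1-\delta}(s)=C\,G_{2,\delta}(s+1)$ for a constant $C$. Since $\deg P_1=2$, we have $C\neq0$, and \eqref{stir} shows that $P_1/C$ has leading coefficient $-(2\pi)^{-2}$. \fine

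\bigskip
{\bf 3. Proof of Theorem 1.} With $\nu,\nu'$ as in Lemma 2.6, write
\[
G_\delta(s)=(2\pi)^{-2s}\Gamma(s+\nu)\Gamma(s+\nu')S_\delta(s).
\]
Then $S_\delta$ is holomorphic for $\sigma>0$ and $S_{1-\delta}(s+1)=-S_\delta(s)$, so $S_\delta$ is entire of period 2. As with the Euler factor in the proof of \cite[Theorem 1]{KPt}, a growth bound makes its Fourier series finite. Indeed $S_\delta(s)\ll|t|^{O(1)}e^{\pi|t|}$ by Stirling's formula, whence
\[
S_\delta(s)=A_+e^{i\pi s}+A_-e^{-i\pi s}+(-1)^\delta A_0.
\]
From \eqref{rec} and $G_\delta(s)\bar G_\delta(1-s)=1$ we get $(s+\nu)(s+\nu')=(s-\bar\nu)(s-\bar\nu')$. So either $\nu'=-\bar\nu$, or $\nu$ and $\nu'$ are both purely imaginary. The reflection formula now gives
\begin{equation}\label{sin}
S_\delta(s)\bar S_\delta(1-s)=4\sin\pi(s+\nu)\sin\pi(s+\nu').
\end{equation}
Hence $A_+A_-\neq0$, and $S_0$ has two zeros modulo 2. Counted with multiplicity, they are among $-\nu$, $1-\nu$, $-\nu'$, $1-\nu'$. They differ by 1 exactly when $A_0=0$.

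Let $A_0=0$. Interchanging $\nu$ and $\nu'$ if necessary, $S_0=S_1$ is a multiple of $\sin\pi(s+\nu')$. By \eqref{sin}, $\nu+\bar\nu'\in\ZZ$, so $\nu'=-\bar\nu$ in either of the two cases above. Thus $G_\delta(s)=\omega(2\pi)^{1-2s}\Gamma(s+\nu)/\Gamma(1-s+\bar\nu)$. If $\Re\nu<0$, the pole at $s=-\nu$ must be cancelled, so $\nu-\nu'=2\Re\nu$ is an integer and we may interchange $\nu$ and $\nu'$. This is the Hecke type.

Let $A_0\neq0$. Then $S_0$ and $S_1$ have no common zero, so $\Gamma(s+\nu)\Gamma(s+\nu')$ has no pole with $\sigma>0$. As $\Re(\nu+\nu')=0$, both $\nu$ and $\nu'$ are purely imaginary. By the location of its zeros, $S_0(s)$ is a multiple of $\cos\frac\pi2(s+\nu-j)\cos\frac\pi2(s+\nu'-j')$ for some $j,j'\in\{0,1\}$. Since
\[
X_\delta(s)=2i^\delta(2\pi)^{-s}\Gamma(s)\cos\tfrac\pi2(s-\delta),\qquad X_{1-\delta}(s+1)=\frac{is}{2\pi}X_\delta(s),
\]
$G_0$ has the Maass form. By \eqref{rec} so has $G_1$, with the same constant. In both cases $|\omega|=1$, because $|G_\delta|=1$ on $\sigma=1/2$. \fine

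\section{Proof of Theorem 2}

Until the last paragraph of this section, $F$ is entire. For a single place and $z=x+iy$ with $y>0$, put
\[
W_z(\xi)=y^{(1-i\theta)/2}W(\xi y)e(\xi x),\qquad W_z'(\xi)=({\rm sgn}\,\xi)^k|\xi|^{-i\theta}W_z(\xi),
\]
where the sign factor is omitted for the Hecke type. Both functions lie in $\K$. Thus $f=f_\ga$ is given by $f(z)=m(\otimes W_{v,z_v})$, and we define $f^*(z)=m'(\otimes W'_{v,z_v})$.

The function $f$ is an eigenfunction of the Laplacian of weight $k_v$ in each variable. By \eqref{conv} it is polynomially bounded in the $y_v^{\pm1}$, uniformly in $x$, and it tends to 0 when one $y_v\to\infty$ with the other variables fixed. Moreover, $f$ has the periods $\LL^\vee$, $f^*$ has the periods $\LL'^\vee$, and $|f(\epsilon z)|=|f(z)|$ for $\epsilon\in U$. If $a(\ga)\neq0$, then $f\neq0$.

\medskip
{\bf Lemma 3.1.} {\sl We have $f(-1/z)=C\prod_v(z_v/|z_v|)^{k_v}f^*(z)$ with a constant $C\neq0$.}

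\medskip
{\sl Proof.} By Lemma 2.2 it suffices to show that at each place $W_{-1/z}=C(z/|z|)^kHW_z'$ with a constant $C\neq0$. For the Hecke type, the Mellin transform of $W_{-1/z}$ at $s$ and that of $W'_z$ at $1-s$ are
\[
\frac{y^{k/2}}{|z|^k}\Gamma(s+\nu)\Big(\frac{-iz}{2\pi}\Big)^{s+\nu}\qquad\text{and}\qquad y^{k/2}\Gamma(1-s+\bar\nu)(-2\pi iz)^{s-1-\bar\nu},
\]
and the claim follows from $1+\nu+\bar\nu=k$.

For the Maass type, $1/G_\delta(s)$ is $\gamma(s,\pi_v\otimes{\rm sgn}^\delta)$ up to a constant independent of $\delta$, where $\pi_v$ is the principal series in the definition of $W$. Also $W_z(\xi)=|\xi|^{-1/2}\W({\rm diag}(\xi,1)h_z)$ with $h_z=y^{-1/2}\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$. Now $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)h_{-1/z}$ is $h_z$ times a rotation, and $\W$ has weight $k$. So the claim is the local functional equation of Jacquet--Langlands \cite[Theorem 5.15]{JL}. \fine

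\medskip
{\bf Lemma 3.2.} {\sl If $f\neq0$, the stabilizer $\Delta$ of $|f|$ in ${\rm PSL}_2(\RR)^n$ is discrete, and $q\in K^\times$.}

\medskip
{\sl Proof.} The group $\Delta$ is closed. By Lemma 3.1 it contains the maps
\[
z\mapsto z+\alpha\quad(\alpha\in\LL^\vee),\qquad z\mapsto\frac z{\beta z+1}\quad(\beta\in\LL'^\vee),\qquad z\mapsto\epsilon z\quad(\epsilon\in U).
\]
The adjoint action of the first two families is polynomial in $\alpha$ and $\beta$. So the Lie algebra of $\Delta$ is invariant under these maps for all $\alpha,\beta\in\RR^n$, and hence is an ideal. If it were non-zero, $|f|$ would be independent of some $z_v$, which contradicts the decay as $y_v\to\infty$. Thus $\Delta$ is discrete.

The rest is a case of Selberg's arithmeticity theorem (see Benoist--Oh \cite{BO}), and we include the short argument. Let $0\neq\beta\in\LL'^\vee$ and $\gamma(z)=z/(\beta z+1)$. For $\epsilon\in U$, the group $\Delta$ contains
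\[
z\mapsto\epsilon\gamma(\epsilon z)=\frac\epsilon\beta-\frac1{\beta^2(z+1/(\epsilon\beta))}.
\]
Composing on both sides with translations from $\LL^\vee$, we bring these maps into a compact set, hence into a finite set. So $\epsilon/\beta$ takes finitely many values modulo $\LL^\vee$, and $(\epsilon-\epsilon')/\beta\in\LL^\vee\subset K$ for some $\epsilon\neq\epsilon'$. Therefore $\beta\in K$. Since $q\beta\in K^\times$, we get $q\in K^\times$. \fine

\medskip
We can now prove Theorem 2. By Lemma 3.2 we may choose the representative of $c$ with $q=1$. Put $\gn=\gc\gd^{-2}=\LL^\vee\LL'^\vee$, and let $\ga$ be any ideal with $f=f_\ga\neq0$. We use two theorems which hold because $K\neq\QQ$ is totally real.

\smallskip\noindent
{\sl a)} (Vaserstein \cite{Va}, Liehl \cite{Li}.) The upper and lower unipotent matrices with off-diagonal entries in a given non-zero ideal of $\OO$ generate a subgroup of finite index in $\SL_2(\OO)$.

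\noindent
{\sl b)} (Serre \cite{Se}.) Every subgroup of finite index in $\SL_2(\OO)$ is a congruence subgroup and has finite abelianization.

\smallskip\noindent
Hence the group generated by the matrices $\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\beta&1\end{smallmatrix}\right)$, with $\alpha\in\LL^\vee$ and $\beta\in\LL'^\vee$, contains a congruence subgroup $\Gamma$ of $\SL_2(\OO)$. The image of $\Gamma$ is a lattice contained in the discrete group $\Delta$, so it has finite index there. Thus a power of $\left(\begin{smallmatrix}1&\alpha\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\\beta&1\end{smallmatrix}\right)$ lies in $\SL_2(\OO)$, and the trace $2+\alpha\beta$ is an algebraic integer. This proves that $\gn$ is integral.

Let $\tilde G$ be the group of pairs $(\gamma,J)$, where $\gamma\in\SL_2(\RR)^n$ has lower rows $(c_v,d_v)$ and $J(z)$ is a constant of modulus 1 times $\prod_v\big((c_vz_v+d_v)/|c_vz_v+d_v|\big)^{k_v}$. This is a central extension by the circle, and its class on the $v$-th factor is $k_v$ modulo 1. By Lemma 3.1, each of the above generators satisfies $f(\gamma z)=J(z)f(z)$ for a unique such $J$. Hence so does each $\gamma\in\Gamma$, and $\tilde G$ splits over $\Gamma$.

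To restrict the weights we follow Deligne \cite{De}. By {\sl b)}, any two splittings over subgroups of finite index agree on a congruence subgroup. This applies in particular to our splitting and its conjugates under $\SL_2(K)$. So the lifted congruence subgroups, together with the topology of the circle, define a group topology on the inverse image of $\SL_2(K)$ in $\tilde G$. The completion is a central extension of $\SL_2$ of the finite adeles. Its difference with $\tilde G$ is a topological central extension of $\SL_2(\Ad_K)$ by the circle which splits over $\SL_2(K)$. The only roots of unity in $K$ are $\pm1$. Therefore, by Moore's theorem \cite{Mo}, this extension is either trivial or induced by the metaplectic double cover, which is non-trivial at every real place. Hence the $k_v$ lie all in $\ZZ$ or all in $\frac12+\ZZ$.

In the first case Lemma 3.1 shows that the multiplier is trivial on the generators, and so on $\Gamma$. In the second case the theta multiplier gives another splitting, which agrees with ours on a congruence subgroup. This proves Theorem 2 for entire $F$.

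In general we apply the above to the function in Lemma 2.1, which has the same weights. The map $\gb\mapsto(\gb,1)$ into $\C$ is injective. So $c=(\gn\gd^2,1)$ for a fractional ideal $\gn$ which, for every prime $\gp$, becomes integral when multiplied by a power of $\gp$. Using two different primes, we see that $\gn$ is integral. \fine

\section{Proof of Theorem 3 and Corollary}

In the two lemmas below, $F\in\S_2^\sharp(K)$ is entire and its coefficients are multiplicative and satisfy {\sl iv)}. For a member of $\S_2(K)$, Lemma 2.1 achieves this by changing a single Euler factor.

\medskip
{\bf Lemma 4.1.} {\sl The weights $k_v$ are integers.}

\medskip
{\sl Proof.} Suppose not. Then all places are of Hecke type, and $f=f_\OO\neq0$ corresponds to a genuine automorphic form on the metaplectic cover of $\SL_2(\Ad_K)$. This form is fixed by the canonical lift of $\SL_2(\OO_\gp)$ for all $\gp$ outside a finite set $S$ containing the primes above 2.

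Let $\xi\in\OO$ be totally positive and of odd order at some $\gp\notin S$. Let $f_0$ be the part of the Fourier series of $f$ with indices $\eta$ coprime to $\xi$, and let $f_1$ be the part with indices $\xi\eta$ for such $\eta$. Then $f_0\neq0$, since $a(\OO)=1$. By multiplicativity,
\[
f_1(z)=C\,a(\xi\OO)f_0(\xi z),\qquad C\neq0.
\]
Adelically, $f_0$ and $f_1$ are averages of upper unipotent translates of $f$ at the primes dividing $\xi$, with weights invariant under $\OO_\gp^\times$. So both are fixed by the lift of ${\rm diag}(d,d^{-1})$ for $d\in\OO_\gp^\times$. Conjugation by ${\rm diag}(\xi,1)$ multiplies this lift by the Hilbert symbol $(\xi,d)_\gp$; see \cite[\S 2]{Ge}. Hence the lift acts on $f_0(\xi z)$ by $(\xi,d)_\gp$, which is $-1$ when $d$ is a non-residue. Therefore $a(\xi\OO)=0$.

Thus, for totally positive $\xi$, the coefficient $a(\xi\OO)$ vanishes unless $\xi\OO$ is a square times one of finitely many ideals. By {\sl iv)}, the sum \eqref{conv} with $\ga=\OO$, restricted to totally positive $\xi$, then converges for $\sigma=3/5$ and $\sigma'=7/10$.

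Since $f^*\neq0$, the measure $m'$ has non-zero mass at a point $\eta$ with positive coordinates. Take $g\in C_c^\infty(\RR)$ with $g(0)=1$ and put $g_v(y)=g(T(y-\eta_v))$. For large $T$, $m'(\otimes g_v)$ equals this mass. The function $H_vg_v$ vanishes for $x<0$, and for $x>0$ it satisfies
\[
H_vg_v(x)\ll T^{-1}x^{-1/4},\qquad H_vg_v(x)\ll T^{2\sigma-1}x^{-\sigma}\quad(\sigma\geq1).
\]
The first bound holds because the kernel of $H_v$ has absolute value $2\pi|J_{k_v-1}(4\pi\sqrt{xy})|$. The second follows from \eqref{H} and \eqref{stir}, since the Mellin transform of $g_v$ is $\ll T^{-1}(1+|t|/T)^{-A}$. Take the geometric mean of the two bounds with weights $9/10$ and $1/10$, for $\sigma=15/4$ and for $\sigma=19/4$. This gives
\[
H_vg_v(x)\ll T^{-1/20}\min(x^{-3/5},x^{-7/10}).
\]
So $m(\otimes H_vg_v)\to0$ as $T\to\infty$, which contradicts Lemma 2.2. \fine

\medskip
{\bf Lemma 4.2.} {\sl There is a representation $\pi$ as in Theorem $3$ whose local $L$-factor at $\gp$ is $\sum_ja(\gp^j)N\gp^{-js}$ for all but finitely many $\gp$.}

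\medskip
{\sl Proof.} By Lemma 4.1, each $|\xi|^{1/2}W_v(\xi)$ is the value at ${\rm diag}(\xi,1)$ of a Whittaker function of weight $k_v$ on $\GL_2(\RR)$ with unitary central character. For the Hecke type this is the lowest weight vector of a discrete series or of a limit of discrete series. Let $\W$ be the product of these functions, and for $h\in\GL_2^+(\RR)^n$ put
\[
\Phi_\ga(h)=\sum_{\xi\in K^\times}N(\xi\ga)^{-1/2}a(\xi\ga)\W({\rm diag}(\xi,1)h).
\]
This is the lift of $N\ga^{-1/2}f_\ga$ to the group, so by Theorem 2 it is invariant under a congruence subgroup of $\SL_2(\OO)$. Moreover $\Phi_{\xi\ga}({\rm diag}(\xi,1)h)=\Phi_\ga(h)$ for totally positive $\xi$.

Let $K_f$ be a small principal congruence subgroup of $\GL_2(\widehat\OO)$. Using strong approximation, define
\[
\Phi\big(\gamma\,{\rm diag}(y,1)\,\kappa h\big)=\Phi_{y\OO}(h)\qquad(\gamma\in\GL_2(K),\ y\text{ a finite idele},\ \kappa\in K_f).
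\]
To see that this is well defined, note that the relation above reduces the question to elements $\gamma$ of determinant 1, and to $y$ in a fixed set of representatives of the narrow ideal classes. For these it is the invariance of finitely many $\Phi_\ga$ under congruence subgroups, which holds once $K_f$ is small enough. Thus $\Phi$ is an automorphic form on $\GL_2(\Ad_K)$. Its Whittaker coefficient at ${\rm diag}(y,1)h$ is $|y|^{1/2}a(y\OO)\W(h)$.

Let $V$ be the space of automorphic forms with the same level and archimedean type as $\Phi$. It is finite-dimensional by Harish-Chandra's theorem \cite{HC}. For $\ga$ coprime to $\gd$ and to the level, let $T_\ga$ be the usual Hecke operator on $V$, divided by $N\ga^{1/2}$. Fix $h_0$ with $\W(h_0)\neq0$. For $T\in{\rm End}(V)$ let $\ell(T)$ be the Whittaker coefficient of $T\Phi$ at $h_0$, divided by $\W(h_0)$. Then $\ell$ is linear and $\ell(T_\ga)=a(\ga)$.

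For a finite set of primes $S$, consider the linear span of the $T_\ga$ with $\ga$ coprime to $S$. It decreases as $S$ grows, so it equals a fixed space $\A$ for all $S$ containing some $S_0$. Given $T,T'\in\A$, write $T$ as a finite combination of operators $T_\ga$ with $\ga$ coprime to $S_0$. Then write $T'$ as a combination of operators $T_\gb$, with $\gb$ coprime to $S_0$ and to all these $\ga$. As $T_\ga T_\gb=T_{\ga\gb}$ and $a$ is multiplicative, we get $TT'\in\A$ and $\ell(TT')=\ell(T)\ell(T')$. So $\ell$ is a character of the commutative algebra $\A\subset{\rm End}(V)$. Consequently $V$ contains a common eigenvector of the $T_\ga$, for $\ga$ coprime to $S_0$, with eigenvalues $a(\ga)$.

This gives an automorphic representation with unitary central character and with the required factors outside $S_0$. By Langlands \cite{La}, we may take it to be cuspidal or the isobaric sum of two Hecke quasi-characters $\psi_1,\psi_2$. In the latter case {\sl iv)} gives $|\psi_i(\gp)|\leq1$ for $\gp\notin S_0$. Since $\psi_1\psi_2$ is unitary, so are $\psi_1$ and $\psi_2$. \fine

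\medskip
To prove Theorem 3 it remains to identify finitely many Euler factors, and we use the argument of Murty--Murty \cite{MM}. Let $F\in\S_2(K)$, let $\pi$ be given by Lemmas 2.1 and 4.2, and fix $\chi$. Then
\[
E(s)=F(s,\chi)/L(s,\pi\otimes\chi)
\]
is a finite product of quotients of local factors. Let $R(s)$ be the quotient of the two completed functions, that is, $E(s)$ times the quotient of their gamma factors. All the local factors involved, including the archimedean ones, are holomorphic and non-zero for $\sigma\geq1/2$. For $F$ this follows from {\sl v)} and $\Re\mu_j\geq0$, and for $\pi$ from the bounds for unitary generic representations of Jacquet--Shalika \cite{JS}. By the two functional equations, $R$ has no zeros or poles at all. Being of finite order, it is the exponential of a polynomial.

Both gamma factors have degree $2n$. So by Stirling's formula $(E'/E)(2+it)$ is a polynomial in $t$ plus $o(1)$ as $t\to+\infty$. It is also an absolutely convergent Dirichlet series without constant term. Hence it is bounded, tends to a limit, and therefore vanishes identically. Thus $E(s)=1$, and Theorem 3 is proved. \fine

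\medskip
For the Corollary, note that cuspidal $L$-functions of $\GL_2$ are entire. So $F(s,1)=L(s,\psi_1)L(s,\psi_2)$ with unitary $\psi_i$, and $L(s,\psi_i)$ has a pole at $s=1$ only when $\psi_i$ is trivial, in which case the pole is simple. \fine

\begin{thebibliography}{99}

\bibitem{BO} Y. Benoist, H. Oh, {\sl Discreteness criterion for subgroups of products of $\SL(2)$}, Transform. Groups {\bf 15} (2010), 503--515.

\bibitem{BFL} A. R. Booker, M. Farmer, M. Lee, {\sl An extension of Venkatesh's converse theorem to the Selberg class}, arXiv:2207.00451.

\bibitem{BLZ} A. R. Booker, M. Lee, N. Zubrilina, {\sl Towards a twistless converse theorem}, arXiv:2611.07921.

\bibitem{CG} J. B. Conrey, A. Ghosh, {\sl On the Selberg class of Dirichlet series: small degrees}, Duke Math. J. {\bf 72} (1993), 673--693.

\bibitem{De} P. Deligne, {\sl Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris {\bf 287} (1978), A203--A208.

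\bibitem{DN} K. Doi, H. Naganuma, {\sl On the functional equation of certain Dirichlet series}, Invent. Math. {\bf 9} (1969), 1--14.

\bibitem{Ge} S. Gelbart, {\sl Weil's Representation and the Spectrum of the Metaplectic Group}, Lecture Notes in Math. 530, Springer 1976.

\bibitem{HC} Harish-Chandra, {\sl Automorphic Forms on Semisimple Lie Groups}, Lecture Notes in Math. 62, Springer 1968.

\bibitem{He} E. Hecke, {\sl \"Uber die Bestimmung Dirichletscher Reihen durch ihre Funktionalgleichung}, Math. Ann. {\bf 112} (1936), 664--699.

\bibitem{Ho} L. H\"ormander, {\sl The Analysis of Linear Partial Differential Operators I}, Springer 1983.

\bibitem{JL} H. Jacquet, R. P. Langlands, {\sl Automorphic Forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer 1970.

\bibitem{JS} H. Jacquet, J. A. Shalika, {\sl On Euler products and the classification of automorphic representations I}, Amer. J. Math. {\bf 103} (1981), 499--558.

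\bibitem{KP1} J. Kaczorowski, A. Perelli, {\sl On the structure of the Selberg class, I: $0\leq d\leq1$}, Acta Math. {\bf 182} (1999), 207--241.

\bibitem{KP7} J. Kaczorowski, A. Perelli, {\sl On the structure of the Selberg class, VII: $1<d<2$}, Ann. of Math. {\bf 173} (2011), 1397--1441.

\bibitem{KPt} J. Kaczorowski, A. Perelli, {\sl Twists, Euler products and a converse theorem for $L$-functions of degree $2$ in the Selberg class}, arXiv:1207.2312.

\bibitem{KPc} J. Kaczorowski, A. Perelli, {\sl Classification of $L$-functions of degree $2$ and conductor $1$}, arXiv:2009.12329.

\bibitem{La} R. P. Langlands, {\sl On the notion of an automorphic representation}, Proc. Sympos. Pure Math. {\bf 33}, Part 1 (1979), 203--207.

\bibitem{LZ} S. Li, P. Zhang, {\sl A converse theorem for $\GL(2)$ with unramified twists}, arXiv:2612.25674.

\bibitem{Li} B. Liehl, {\sl On the group $\SL_2$ over orders of arithmetic type}, J. reine angew. Math. {\bf 323} (1981), 153--171.

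\bibitem{Mo} C. C. Moore, {\sl Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES {\bf 35} (1968), 5--70.

\bibitem{MM} M. R. Murty, V. K. Murty, {\sl Strong multiplicity one for Selberg's class}, C. R. Acad. Sci. Paris {\bf 319} (1994), 315--320.

\bibitem{Per} A. Perelli, {\sl Converse theorems: from the Riemann zeta function to the Selberg class}, arXiv:1605.02354.

\bibitem{Sel} A. Selberg, {\sl Old and new conjectures and results about a class of Dirichlet series}, Proc. Amalfi Conf. Analytic Number Theory, Salerno 1992, 367--385.

\bibitem{Se} J.-P. Serre, {\sl Le probl\`eme des groupes de congruence pour $\SL_2$}, Ann. of Math. {\bf 92} (1970), 489--527.

\bibitem{Va} L. N. Vaserstein, {\sl On the group $\SL_2$ over Dedekind rings of arithmetic type}, Mat. Sb. {\bf 89} (1972), 313--322.

\bibitem{Zh} P. Zhang, {\sl On converse theorems for Hilbert modular forms assuming unramified twists}, arXiv:2404.01449.

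\end{thebibliography}

\end{document}
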